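\documentclass[12pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ep}{\varepsilon}
\newcommand{\std}{\omega_{std}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Gromov width of hypersurfaces]{The Gromov width of hypersurfaces of large degree.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y\subset\CP^N$ be a projective manifold of dimension $n+1$ and let $X$ be a smooth section of $Y$ by a hypersurface of degree $d$. We show that if $d\geq d(n)$, then volume is the only obstruction to embedding into $X$ a symplectic ball, an ellipsoid, or a finite collection of balls. In particular the Gromov width of $X$ is $(d\deg Y)^{1/n}$. The threshold $d(n)=O(n^{4/3})$ does not depend on $Y$. We also show that the Gromov width of the quintic threefold is $5^{1/3}$, which is larger than all of its Seshadri constants. The proof uses a degeneration of $X$ to a product of affine curves of positive genus.
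\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gromov's nonsqueezing theorem \cite{G} shows that a symplectic manifold can have large volume and still contain no large symplectic ball. To measure this, let
$$E(c_1,\ldots,c_n)=\Big\{z\in\C^n\ \Big|\ \sum_{i=1}^n\frac{\pi|z_i|^2}{c_i}<1\Big\}$$
be the ellipsoid with the standard form $\std$, and let $B^{2n}_a=E(a,\ldots,a)$ be the ball of capacity $a$. The \textbf{Gromov width} of a symplectic manifold $(M^{2n},\omega)$ is the largest capacity, in the sense of a supremum, of a ball that embeds symplectically into $M$. We write $\vol M=\int_M\omega^n$. Then $\vol E(c_1,\ldots,c_n)=c_1\cdots c_n$, and the Gromov width is at most $(\vol M)^{1/n}$. Following \cite{EV1}, we say that ball packings of $M$ are \textbf{unobstructed} if closed balls of capacities $a_1,\ldots,a_k$ embed disjointly into $M$ whenever $\sum a_i^n<\vol M$. An embedding of a compact set always means a symplectic embedding of a neighborhood of that set.

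In this paper we consider hypersurfaces in projective manifolds. They carry the Fubini--Study form, normalized so that a line has area $1$. The volume of a projective manifold is then its degree. For $n\geq2$ put
$$d(n)=\min\Big\{2^i3^j\ ;\ \binom{i+j}{i}\geq n\Big\}.$$
Thus $d(2)=6$, $d(3)=12$, $d(4)=24$, $d(5)=d(6)=36$ and $d(10)=72$. Taking $i=j$ and using $\log_46<4/3$ gives $d(n)=O(n^{4/3})$.

\begin{theorem}\label{main}
Let $Y\subset\CP^N$ be a connected projective manifold of dimension $n+1\geq3$, and let $X$ be the transverse intersection of $Y$ with a hypersurface of degree $d\geq d(n)$. The Gromov width of $X$ is exactly
$$(\vol X)^{1/n}=(d\deg Y)^{1/n}.$$
Moreover,
\begin{enumerate}
\item every ellipsoid of volume less than $\vol X$ embeds into $X$,
\item ball packings of $X$ are unobstructed.
\end{enumerate}
\end{theorem}

The threshold has to grow at least linearly in $n$, because hypersurfaces of degree $2\leq d\leq n$ in $\CP^{n+1}$ are covered by lines and have Gromov width $1$. The theorem extends to complete intersections.

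\begin{theorem}\label{ci}
Fix $n\geq2$. For all but finitely many multidegrees $(d_1,\ldots,d_c)$ with $c\geq1$ and $d_i\geq2$, the following holds. If $X$ is the transverse intersection of a connected projective manifold $Y$ of dimension $n+c$ with hypersurfaces of degrees $d_1,\ldots,d_c$, then the Gromov width of $X$ is $(\vol X)^{1/n}$, and (1) and (2) hold for $X$.
\end{theorem}

In $\CP^4$ we can treat every smooth hypersurface that is not Fano.

\begin{theorem}\label{threefolds}
Ball packings of a smooth hypersurface of degree $d\geq5$ in $\CP^4$ are unobstructed. In particular the Gromov width of the quintic threefold is $5^{1/3}$.
\end{theorem}

Most known values of the Gromov width in higher dimensions are determined by a rational curve. The model case is that of coadjoint orbits. Pabiniak \cite{P} obtained the lower bound for regular orbits of the special orthogonal group from the Gelfand--Tsetlin system. The general formula was then established by Caviedes Castro \cite{CC}, by Fang, Littelmann and Pabiniak \cite{FLP}, and by Hoffman and Lane \cite{HL}. All these lower bounds come from torus actions and toric degenerations.

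Much less is known when there is no rational curve through a general point. Latschev, McDuff and Schlenk \cite{LMS} filled linear four-tori by a ball. Entov and Verbitsky \cite{EV1,EV2} proved that packings are unobstructed for K\"ahler tori, for hyperk\"ahler manifolds of maximal holonomy, and for other limits of K\"ahler manifolds that are not covered by proper subvarieties. A general projective manifold is known to be filled by a sufficiently thin ellipsoid \cite{O,BH} and by sufficiently many equal balls \cite{B,BH,OA2}, but these results do not give one large ball. For hypersurfaces in $\CP^{n+1}$, Ito \cite{I} proved that the Seshadri constant, and hence the Gromov width \cite{MP}, is at least $\lfloor d^{1/n}\rfloor$. This settles the case when $d$ is an $n$-th power. For very general surfaces of degree at least $4$ in $\CP^3$, Cao \cite{C} recently proved that the Seshadri constants are maximal.

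Theorems \ref{main} and \ref{threefolds} cannot be proved by estimating Seshadri constants. If $2\leq d<2^n$, then the Seshadri constant of every smooth hypersurface of degree $d$ in $\CP^{n+1}$, at every point, is strictly less than $d^{1/n}$. This is explained in Appendix \ref{notenough}.

To prove Theorem \ref{main} we replace the toric degeneration by a degeneration to a product of $n$ affine curves, of which $n-1$ have genus one. It is obtained by nesting the equation $y_1^2+y_2^3+1=0$ along a binary tree, and it loses no volume. The product contains a domain which looks like a very thin ellipsoid, except that each short axis carries a handle. We then use each handle to lengthen its axis, at the expense of the long axis and again with no loss of volume. The idea of wrapping around a handle is due to Polterovich and Guth \cite{Gu}, and the shears are of the kind used in \cite{T,S,LMS}. The Gromov width in Theorems \ref{main} and \ref{ci}, and statement (1), need only classical tools. For statement (2) and for Theorem \ref{threefolds} we also use the Hamiltonian comparison lemma from OpenAI's solution of the Siegel--Yao conjecture \cite{OA1}, recalled here as Lemma \ref{comparison}.

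We do not settle the remaining degrees $n<d<d(n)$, which include the quartic threefold. We also do not treat K\"ahler classes other than the hyperplane class.

\textbf{Organization.} Section \ref{prelim} contains preliminaries on K\"ahler potentials, affine curves and packings over a surface. In Section \ref{degeneration} we construct the degeneration, and in Section \ref{trading} we construct the basic four-dimensional embedding. Theorems \ref{main} and \ref{ci} are proved in Section \ref{proofmain}, and Theorem \ref{threefolds} in Section \ref{small}. Appendix \ref{notenough} compares our results with Seshadri constants. Appendix \ref{proofs} contains the proofs of two statements from Section \ref{prelim}.

\section{Preliminaries}\label{prelim}

\subsection{Potentials and Moser's method}
We normalize $d^c$ by $dd^c=\frac{i}{2\pi}\partial\bar\partial$. The Fubini--Study form on $\C^N\subset\CP^N$ is then $dd^c\log(1+|x|^2)$. For $w\in\C$ put $\mu=\pi|w|^2$ and $\vartheta=\arg(w)/2\pi$, so that $\std=d\mu\wedge d\vartheta$.

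The Levi form of $\log\sum e^{f_i}$ dominates a convex combination, with positive coefficients, of the Levi forms of the $f_i$. This is how we check that the potentials below are strictly plurisubharmonic. The next two lemmas are standard; compare \cite{WN}.

\begin{lemma}\label{growth}
Let $\varphi_1,\varphi_2$ be smooth strictly plurisubharmonic functions on a complex manifold $M$, with $\varphi_2-\varphi_1\to+\infty$ at infinity. Then every compact subset of $(M,dd^c\varphi_1)$ embeds into $(M,dd^c\varphi_2)$.
\end{lemma}

\begin{proof}
Choose a constant $A$ with $\varphi_1+A>\varphi_2+1$ on the compact set. A regularized maximum $\psi$ of $\varphi_1+A$ and $\varphi_2$ is strictly plurisubharmonic. It equals $\varphi_1+A$ near the given set and equals $\varphi_2$ near infinity. Apply Moser's method to the segment of K\"ahler forms from $dd^c\psi$ to $dd^c\varphi_2$, with the compactly supported primitive $d^c(\varphi_2-\psi)$.
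\end{proof}

\begin{lemma}\label{stable}
Let $W$ be a K\"ahler manifold and let $F_\lambda\colon W\to\C^l$ be a holomorphic family of holomorphic maps. Assume that $F_0$ is a submersion along $F_0^{-1}(0)$. If a finite disjoint union of closed ellipsoids embeds into $F_0^{-1}(0)$, then it embeds into the regular part of $F_\lambda^{-1}(0)$ for all small $\lambda$.
\end{lemma}

\begin{proof}
By the implicit function theorem, slightly larger ellipsoids have disjoint smooth embeddings into $F_\lambda^{-1}(0)$ which converge in $C^\infty$ to the given ones. The pulled back forms differ from $\std$ by small closed forms. These have small primitives because ellipsoids are convex. Moser's method corrects the embeddings near the original ellipsoids.
\end{proof}

\subsection{Curves with an exhaustion}

\begin{definition}
An \textbf{exhausted curve} is a connected noncompact Riemann surface $C$ with a smooth proper function $\rho\colon C\to[1,\infty)$, such that the critical set of $\rho$ is compact, $\log\rho$ is strictly subharmonic, and the \textbf{mass} $m=\int_Cdd^c\log\rho$ is finite.
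\end{definition}

\begin{example}\label{affine}
Let $C$ be a smooth connected closed algebraic curve in $\C^l$. Give the coordinates $y_j$ positive integer weights $k_j$, and put
$$\rho=\sum_j(1+|y_j|^2)^{1/k_j}.$$
This function is semialgebraic, so it has finitely many critical values on $C$. Hence $(C,\rho)$ is an exhausted curve. By Stokes' theorem its mass is the sum, over the punctures of $C$, of the numbers $\max_j(\text{order of the pole of }y_j)/k_j$.
\end{example}

We will use the function $r=\eta\rho$ for small $\eta>0$, and the area form $\sigma=dd^cr$. For fixed $s>0$ and small $\eta$, the set $\{r\leq s\}$ is a deformation retract of $C$. Applying Stokes' theorem twice gives
\begin{equation}\label{area}
\area\{r\leq s\}=s\int_{\{\rho\leq s/\eta\}}dd^c\log\rho\ \longrightarrow\ sm\qquad\text{as }\eta\to0.
\end{equation}
The Liouville field $\xi$, defined by $\iota_\xi\sigma=d^cr$, equals $\nabla r/\Delta r$ in a local holomorphic coordinate. Since $\log r$ is subharmonic, $0\leq dr(\xi)\leq r$. Therefore the flow $L^t$ of $\xi$ is complete, and
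\begin{equation}\label{liouville}
t\mapsto e^{-t}r(L^tz)\ \text{ is nonincreasing.}
\end{equation}
We have $(L^t)^*d^cr=e^td^cr$. This remains true when $t$ is a function rather than a constant, because $d^cr(\xi)=0$.

The next lemma generalizes the embedding of the ball into projective space.

\begin{lemma}\label{join}
Let $C_0,\ldots,C_{n-1}$ be exhausted curves. The set $\{\sum r_i<1\}\subset\prod C_i$, with the form $\sum\sigma_i$, embeds into $\prod C_i$ with the form $dd^c\log(1+\sum r_i)$.
\end{lemma}

\begin{proof}
Let $z=(z_i)$ be a point of this set. By (\ref{liouville}), the function $e^{-t}(1+\sum r_i(L^tz_i))$ has negative derivative in $t$. It is larger than $1$ at $t=0$ and smaller than $1$ for large $t$. So it equals $1$ at a unique time $t(z)$, which is smooth in $z$. The map $z\mapsto z'=(L^{t(z)}z_i)$ is injective, since $e^{t(z)}=1+\sum r_i(z_i')$. It pulls back
$$d^c\log\Big(1+\sum r_i\Big)=\frac{\sum d^cr_i}{1+\sum r_i}$$
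to $e^{t}\sum d^cr_i/e^{t}=\sum d^cr_i$.
\end{proof}

We also need area preserving charts that respect $r$ up to a small error. The following lemma is proved in Appendix \ref{proofs}. Part (3) is well known \cite{T,S}.

\begin{lemma}\label{charts}
Let $(C,\rho)$ be an exhausted curve of mass $m$, and let $\ep>0$. Statements (1) and (2) hold for all sufficiently small $\eta$.
\begin{enumerate}
\item The disc $\{\pi|w|^2<m\}$ embeds into $(C,\sigma)$ so that $r\leq\pi|w|^2/m+\ep$.
\item If $C$ has positive genus, there is an embedding
$$\chi\colon\big((0,m)\times\R/\Z,\ dy\wedge d\theta\big)\to(C,\sigma),\qquad r(\chi(y,\theta))\leq y/m+\ep,$$
and a closed one-form $\alpha$ with compact support in $\{r<\ep\}$, such that $\chi^*\alpha=d\theta+dg$ for a smooth function $g$.
\item For any $R,\delta>0$, the disc $\{\pi|w|^2<R\}$ embeds into the strip $((0,\infty)\times(0,1),\,dp\wedge d\theta)$ so that $p\leq\pi|w|^2+\delta$.
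\end{enumerate}
\end{lemma}

\subsection{Packing over a surface with a handle}\label{surface}
For $u\in\C^{n-1}$ put $p_i=\pi|u_i|^2$ and $|p|=\sum p_i$. Let
$$\Delta=\Big\{p\in\R^{n-1}_{\geq0}\ ;\ \sum p_i/b_i\leq1\Big\},\qquad F=\{u\in\C^{n-1}\ ;\ p\in\Delta\}.$$
We regard functions on $\Delta$ as functions on the closed ellipsoid $F$.

\begin{lemma}[OpenAI, {\cite[Section 2]{OA1}}]\label{comparison}
Let $P$ be a continuous concave function on $\Delta$ with positive integral. Assume that $\inf_{\Delta\setminus\tau\Delta}P>0$ for some $0<\tau<1$. Then there are a smooth function $K$ on $\Delta$ and a Hamiltonian isotopy $q_s$, $0\leq s\leq1$, which preserves $F$ and starts at the identity, such that
$$(K-P)\circ q_1<K\quad\text{on }F.$$
The Hamiltonians of the isotopy Poisson commute with $\sum p_i/b_i$ near $\partial F$, uniformly in time.
\end{lemma}

Let $\Sigma$ be a compact connected oriented surface with nonempty boundary. A smooth family $\Gamma_p$, $p\in\Delta$, of one-forms on $\Sigma$ defines a one-form $\Gamma$ on $\Sigma\times F$. Writing $d\Gamma_p$ for the differential on $\Sigma$ with $p$ fixed, we have
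$$(\std+d\Gamma)^n=n\,\std^{n-1}\wedge d\Gamma_p.$$
So $\std+d\Gamma$ is symplectic when every $d\Gamma_p$ is positive.

\begin{proposition}\label{packing}
Assume that $\Sigma$ has positive genus and that $d\Gamma_p>0$ for all $p$. Let $H$ be a positive continuous concave function on $\Delta$ with $\int_\Sigma d\Gamma_p>H(p)$. If
$$a_1,\ldots,a_k<\min b_i\qquad\text{and}\qquad\sum a_j^n<n!\int_\Delta H,$$
then the closed balls of capacities $a_1,\ldots,a_k$ embed disjointly into the interior of $(\Sigma\times F,\std+d\Gamma)$.
\end{proposition}

This is a version of the surface packing lemma of \cite[Section 3]{OA1}. In Appendix \ref{proofs} we deduce it from Lemma \ref{comparison}, following the idea of that paper.

\section{Degeneration to a product of curves}\label{degeneration}

Let $Y\subset\CP^N$ be a connected projective manifold of dimension $n+c$. Let $X$ be its transverse intersection with hypersurfaces of degrees $d_1,\ldots,d_c$. By the theorems of Ehresmann and Moser, the symplectomorphism type of $X$ does not depend on the hypersurfaces. Choose a general hyperplane at infinity. Write $Y^\circ=Y\cap\C^N$, with coordinates $x=(x_1,\ldots,x_N)$ of weight $1$.

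\begin{definition}\label{defdeg}
A \textbf{degeneration} of $X$ consists of variables $y_1,\ldots,y_l$ with positive integer weights $k_1,\ldots,k_l$, and of $l+c$ polynomial equations on $Y^\circ\times\C^l$, depending polynomially on $\tau\in\C$, with the following properties.
\begin{enumerate}
\item For $\tau\neq0$ the first $l$ equations are equivalent to $y_j=y_j^\tau(x)$, where $y_j^\tau$ is a polynomial of degree at most $k_j$. After this substitution, the last $c$ equations are polynomials in $x$ of degrees at most $d_1,\ldots,d_c$.
\item For $\tau=0$ the equations have independent differentials along their common zero set $Z$.
\end{enumerate}
We attach to it the strictly plurisubharmonic function
$$\Phi=\log\Big(\sum_i(1+|x_i|^2)+\sum_j(1+|y_j|^2)^{1/k_j}\Big).$$
\end{definition}

\begin{proposition}\label{transfer}
Let $\Psi$ be a smooth strictly plurisubharmonic function on $Z$ such that $\Psi-\Phi$ is bounded above. Suppose that a finite disjoint union of closed ellipsoids embeds into $(Z,dd^c\Psi)$. Then for every $0<s<1$ the same union, with all capacities multiplied by $s$, embeds into $X$.
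\end{proposition}

\begin{proof}
The function $\Phi$ is proper on $Z$, so Lemma \ref{growth} applies to $\sqrt s\,\Psi$ and $\Phi$. Hence the union, scaled by $\sqrt s$, embeds into $(Z,dd^c\Phi)$.

Add to the last $c$ equations small polynomials in $x$ of degrees $d_1,\ldots,d_c$, and take $\tau\neq0$ small. By Lemma \ref{stable} the embedding persists in the new zero set. Choose the added polynomials to be general. By Bertini's theorem, this zero set is then the graph of $y^\tau$ over the affine part $X^\circ$ of a transverse intersection of multidegree $(d_1,\ldots,d_c)$.

The bounds on the degrees of the $y_j^\tau$ give
$$\Phi(x,y^\tau(x))\leq\log(1+|x|^2)+O(1).$$
Now apply Lemma \ref{growth} on $X^\circ$ to $\sqrt s\,\Phi(x,y^\tau(x))$ and $\log(1+|x|^2)$.
\end{proof}

Call a degeneration \textbf{split} if its variables can be divided into $n$ groups so that $Z=C_0\times\cdots\times C_{n-1}$, where $C_i$ is a connected curve in the variables of the $i$-th group. Each $C_i$ is then an exhausted curve as in Example \ref{affine}, with a function $\rho_i$ and a mass $m_i$, and $\Phi=\log\sum\rho_i$.

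We now construct split degenerations of a hypersurface $X\subset Y$ of degree $d$. By a \textbf{weighted tree} we mean a rooted binary tree with a positive integer weight $k_v$ at each vertex $v$, such that the two children $v',v''$ of each internal vertex $v$ have weights
$$k_{v'}=k_v/e_v,\qquad k_{v''}=k_v/3,\qquad\text{where }e_v\in\{2,3\}.$$

\begin{proposition}\label{tree}
Suppose that there is a weighted tree with $n$ leaves whose root has weight $k\leq d$. Then $X$ has a split degeneration with $m_0m_1\cdots m_{n-1}=\vol X$. The curves $C_1,\ldots,C_{n-1}$ correspond to the internal vertices $v$. They have genus one and masses $3e_v/k_v$.
\end{proposition}

\begin{proof}
Take one variable $y_v$ of weight $k_v$ for each vertex, and denote the root by $o$. For each leaf $v$ choose a general polynomial $P_v(x)$ of degree $k_v$. Choose also a general polynomial $g(x)$ of degree $d-k$. Consider the equations
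\begin{align*}
P_v(x)&=\tau y_v&&\text{if $v$ is a leaf,}\\
y_{v'}^{e_v}+y_{v''}^3+1&=\tau y_v&&\text{if $v$ is internal,}\\
y_o\,g(x)&=1.
\end{align*}
Let $\tau\neq0$. Working from the leaves towards the root, we see that each $y_v$ is a polynomial in $x$ of degree at most $k_v$. The last equation then has degree at most $d$.

For $\tau=0$ the equations separate. Each internal vertex gives the smooth curve
$$C_v=\{y_{v'}^{e_v}+y_{v''}^3+1=0\}$$
of genus one. The function $y_{v'}$ has degree $3$ on $C_v$, and $|y_{v'}|^{1/k_{v'}}$ is comparable to $|y_{v''}|^{1/k_{v''}}$ at infinity. So the mass of $C_v$ is $m_v=3/k_{v'}=3e_v/k_v$.

The remaining variables $x$ and $y_o$ give a curve $C_0$. To describe it, let $D\subset Y$ be the projective curve cut out by the $n$ polynomials $P_v$. By Bertini's theorem $D$ is smooth, connected and transverse to the hyperplane at infinity. The curve $C_0$ is the graph of $1/g$ over the affine part of $D$, with the zeros of $g$ removed. All these equations have independent differentials, so we have a split degeneration.

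The curve $C_0$ has $\deg D$ punctures at infinity, each contributing $1$ to its mass. It has $(d-k)\deg D$ punctures at the zeros of $g$, each contributing $1/k$. Thus $m_0=(d/k)\deg D$. Finally, $k_{v'}k_{v''}=k_v/m_v$ at each internal vertex, so
$$\deg D=\deg Y\prod_{v\text{ leaf}}k_v=\frac{k\deg Y}{\prod_{v\text{ internal}}m_v}.$$
Therefore the product of all the masses is $d\deg Y$.
\end{proof}

\section{Trading area through a handle}\label{trading}

Let $C$ be an exhausted curve of mass $m$. If $C$ were a plane, the domain $\{r+\pi|w|^2/b<1\}$ in $C\times\C$ would be close to the ellipsoid $E(m,b)$. We now show that if $C$ has a handle, then this domain nearly contains every ellipsoid of the same volume whose short axis is at most $b$. The embedding controls the defining functions at every point. This is what will allow us to iterate it.

\begin{lemma}\label{trade}
Let $C$ be an exhausted curve of positive genus and mass $m$, and let $\ep,\eta$ be as in Lemma \ref{charts}. Let $b,c_1,c_2>0$ satisfy
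$$c_1c_2=mb,\qquad\max\{c_1,c_2\}\geq m.$$
Then every compact subset of $E(c_1,c_2)$ has an embedding $(z_1,z_2)\mapsto(z,w)$ into $(C\times\C,\sigma+\std)$ such that
$$r(z)+\frac{\pi|w|^2}{b}\leq\frac{\pi|z_1|^2}{c_1}+\frac{\pi|z_2|^2}{c_2}+2\ep.$$
\end{lemma}

\begin{proof}
We may assume that $c_1\geq m$, and hence $c_2\leq b$. Put
$$\kappa=\frac{m}{c_2}=\frac{c_1}{b},\qquad\mu_i=\pi|z_i|^2.$$
Choose $\delta>0$ so that $\delta/c_1+\delta/c_2<\ep$, and $\mu_2+\delta<c_2$ near the given compact set. The embedding is a composition of three maps.

\emph{Step 1.} By Lemma \ref{charts}(3), send $z_1$ to a point $(p,\theta)$ of the strip with $0<p\leq\mu_1+\delta$. Then apply the shear
$$(p,\theta,z_2)\mapsto(p',\theta,z_2')=(p+\kappa\mu_2,\ \theta,\ e^{-2\pi i\kappa\theta}z_2).$$
It is injective and preserves $dp\wedge d\theta+\std$. Note that $|z_2'|=|z_2|$.

\emph{Step 2.} By Lemma \ref{charts}(3) again, send $z_2'$ to a point $(q,\psi)$ of the strip with $0<q\leq\mu_2+\delta$. Define
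$$\theta'=\theta+\psi/\kappa\in\R/\Z,\qquad\mu=p'/\kappa-q+\delta,\qquad w'=\sqrt{\mu/\pi}\,e^{-2\pi i\psi}.$$
Here $\mu=p/\kappa+(\mu_2+\delta-q)$ is positive. The map $(p',\theta,q,\psi)\mapsto(p',\theta',w')$ is injective, since $w'$ determines $\mu$ and $\psi$. It is symplectic, since
$$dp'\wedge d\theta'-d\mu\wedge d\psi=dp'\wedge d\theta+dq\wedge d\psi.$$
Put $y=p'-\kappa(\mu-\delta)=\kappa q$. Then $0<y<m$. In the coordinates $(y,\theta',w')$ the symplectic form is
\begin{equation}\label{twisted}
d(y+\kappa\mu)\wedge d\theta'+\std,\qquad\mu=\pi|w'|^2.
\end{equation}
Using $c_2\leq b$ and $q\leq\mu_2+\delta$, we obtain
\begin{equation}\label{estimate}
\frac ym+\frac\mu b=\frac p{c_1}+q\Big(\frac1{c_2}-\frac1b\Big)+\frac{\mu_2+\delta}b\leq\frac{\mu_1+\delta}{c_1}+\frac{\mu_2+\delta}{c_2}.
\end{equation}

\emph{Step 3.} It remains to remove the term $\kappa\,d\mu\wedge d\theta'$ from (\ref{twisted}). The shear of Step 1 is not available, because $\theta'$ is periodic and $\kappa$ need not be an integer. This is where we use the handle.

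Take $\chi$, $\alpha$ and $g$ from Lemma \ref{charts}(2). Let $f_t$ be the flow of the vector field $v$ defined by $\iota_v\sigma=\alpha$. It is supported in $\{r<\ep\}$, and it preserves $\sigma$ and $\alpha$. Define
$$G_1(y,\theta',w')=\big(\chi(y,\theta'),\ e^{-2\pi i\kappa g(y,\theta')}w'\big),\qquad G_2(z,w)=\big(f_{\kappa\mu}(z),\ w\big),$$
where $\mu=\pi|w|^2=\pi|w'|^2$. The map $G_1$ is an embedding and $G_2$ is a diffeomorphism of $C\times\C$. We have
$$G_2^*(\sigma+\std)=\sigma+\kappa\,d\mu\wedge\alpha+\std.$$
The pullback of this form by $G_1$ is
$$dy\wedge d\theta'+\kappa\,d\mu\wedge(d\theta'+dg)+\std-\kappa\,d\mu\wedge dg,$$
which is (\ref{twisted}).

Both maps preserve $\mu$. The map $G_2$ moves only points with $r<\ep$, and it keeps them in that set. So $r\leq y/m+\ep$ at the image point. Together with (\ref{estimate}), this proves the lemma.
\end{proof}

\section{The proof of the Main Theorem}\label{proofmain}

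\begin{proposition}\label{criterion}
Suppose that $X$ has a split degeneration in which $C_1,\ldots,C_{n-1}$ have positive genus and $m_0\cdots m_{n-1}=\vol X$. Put $a=(\vol X)^{1/n}$.
\begin{enumerate}
\item If $m_1,\ldots,m_{n-1}\leq a$, then every ellipsoid of volume less than $\vol X$ embeds into $X$, and ball packings of $X$ are unobstructed.
\item If $n=3$ and $m_2\leq a\leq m_0$, then ball packings of $X$ are unobstructed.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $r_i=\eta\rho_i$ and $\Psi=\log(1+\sum r_i)$. Then $\Psi-\Phi$ is bounded on $Z$. The volume conditions are strict inequalities, so the factor $s$ in Proposition \ref{transfer} is harmless. By that proposition and Lemma \ref{join}, it is enough to construct the embeddings into
\begin{equation}\label{model}
\Big(\Big\{\sum r_i<1\Big\},\ \sum\sigma_i\Big),
\end{equation}
for a value of $\eta$ that we are free to choose.

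Let $j\leq n-1$ and $c_1,\ldots,c_j>0$. Define $b_0=m_0$ and $b_i=b_{i-1}m_i/c_i$. Suppose that
\begin{equation}\label{condition}
c_i\geq m_i\quad\text{or}\quad c_i\leq b_{i-1},\qquad\text{for }i=1,\ldots,j.
\end{equation}
Then $c_ib_i=m_ib_{i-1}$ and $\max\{c_i,b_i\}\geq m_i$. Let
$$Q=\sum_{i=1}^j\frac{\pi|z_i|^2}{c_i}+\frac{\pi|w|^2}{b_j},$$
and fix $\gamma,\ep>0$ with $2n\ep<\gamma$. Apply Lemma \ref{trade} to the pair $(z_j,w)$. It replaces this pair by a point of $C_j$ and a new coordinate $w$, with $b_{j-1}$ in place of $b_j$. Next apply the lemma to $(z_{j-1},w)$, and so on. At the end, send $w$ to $C_0$ by Lemma \ref{charts}(1). Each step increases the defining function by at most $2\ep$, so every step is defined. For all small $\eta$ we obtain an embedding
\begin{equation}\label{chain}
\{Q\leq1-\gamma\}\to C_0\times\cdots\times C_j\qquad\text{with}\qquad r_0+\cdots+r_j\leq Q+2n\ep.
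\end{equation}

\emph{Ellipsoids.} Let $c_1\leq\cdots\leq c_n$ with $c_1\cdots c_n=a^n$, and take $j=n-1$. Then $b_{n-1}=c_n$. To check (\ref{condition}), suppose that $c_i<m_i$. Then $c_1,\ldots,c_i<a$, and so
$$b_{i-1}=\frac{a^n}{c_1\cdots c_{i-1}\,m_i\cdots m_{n-1}}\geq a>c_i.$$
Hence (\ref{chain}) embeds the ellipsoid with capacities $(1-\gamma)c_i$ into (\ref{model}), for every small $\gamma>0$.

\emph{Collections of balls.} Let $\sum a_i^n<a^n$. Take $j=n-2$ and $c_1=\cdots=c_{n-2}=a$. Condition (\ref{condition}) holds in both cases (1) and (2), and $b_{n-2}=a^2/m_{n-1}\geq a$. The function $Q$ is now defined on $\C^{n-1}$. In the notation of Subsection \ref{surface}, put
$$F=\{Q\leq1-2\gamma\},\qquad\Sigma=\{r_{n-1}\leq\gamma\}\subset C_{n-1},\qquad e^{t(u)}=\frac{1-\gamma-Q(u)}{\gamma}\geq1.$$
By (\ref{liouville}), the map $(z,u)\mapsto(L^{t(u)}z,u)$ sends $\Sigma\times F$ into $\{r_{n-1}+Q\leq1-\gamma\}$. It pulls back $\sigma_{n-1}+\std$ to $\std+d\Gamma$, where $\Gamma=e^{t}d^cr_{n-1}$. For small $\eta$ the surface $\Sigma$ is connected and has positive genus, and (\ref{area}) gives
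$$\int_\Sigma d\Gamma_p>H(p):=(1-\gamma)\,m_{n-1}\,(1-\gamma-Q).$$
The function $H$ is affine and positive on $\Delta$. As $\gamma\to0$, the number $n!\int_\Delta H$ tends to $m_{n-1}a^{n-2}b_{n-2}=a^n$. All the axes of $F$ are at least $(1-2\gamma)a$, which exceeds $\max a_i$ for small $\gamma$.

Proposition \ref{packing} therefore embeds the balls into $\{r_{n-1}+Q\leq1-\gamma\}$. Composing with the product of (\ref{chain}) and the identity of $C_{n-1}$, we embed them into (\ref{model}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $d(n)=2^i3^j$, where $\binom{i+j}{i}\geq n$. Start with a root of weight $d(n)$. Whenever a leaf has weight $k$ divisible by $6$, we may give it two children of weights $k/2$ and $k/3$. By Pascal's rule, doing this as long as possible produces $\binom{i+j}{i}$ leaves. We stop when there are $n$ leaves.

Proposition \ref{tree} now gives a split degeneration in which $C_1,\ldots,C_{n-1}$ have masses $6/k_v\leq1\leq(\vol X)^{1/n}$. Proposition \ref{criterion}(1) proves statements (1) and (2). The value of the Gromov width follows from (1).
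\end{proof}

\begin{proof}[Proof of Theorem \ref{ci}]
If some $d_i\geq d(n)$, apply Theorem \ref{main} to the intersection of $Y$ with general hypersurfaces of the other degrees. So assume that all $d_i<d(n)$. After excluding finitely many multidegrees, we have $c\geq3n$ and $(\vol X)^{1/n}\geq2^{c/n}\geq d(n)$.

Since $c\geq3n$, either $n-1$ of the degrees are at least $3$, or $2(n-1)$ of them are equal to $2$. In the first case, for each of these $n-1$ degrees $d_i$ take two variables $y',y''$ of weight $1$ and the equation
$$(y')^{d_i}+(y'')^{d_i}+1=0.$$
This curve has positive genus and mass $d_i$. In the second case, for each of $n-1$ pairs of quadrics take three variables of weight $1$ and two general quadratic equations in them. This curve has genus one and mass $4$.

For each new variable $y$ add an equation $\ell(x)=\tau y$, with $\ell$ general of degree one. For each unused degree $d_i$ add a general equation in $x$ of that degree. We obtain a split degeneration. Its curve $C_0$ is the affine part of a general complete intersection curve in $Y$, so $m_0$ is $\deg Y$ times the product of the unused degrees. The product of all the masses is therefore $\vol X$. The masses $m_1,\ldots,m_{n-1}$ are at most $d(n)$, so Proposition \ref{criterion}(1) applies.
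\end{proof}

\section{Hypersurfaces of smaller degree}\label{small}

In this section we prove Theorem \ref{threefolds}.

\subsection{Degree at least six}
Take the tree whose root has weight $6$ and children of weights $3$ and $2$, and in which the vertex of weight $3$ has two children of weight $1$. Proposition \ref{tree} gives a split degeneration with
$$m_0=d/3,\qquad m_1=3,\qquad m_2=1.$$
For $d\geq6$ we have $1\leq d^{1/3}\leq d/3$, so Proposition \ref{criterion}(2) applies.

\subsection{The quintic}
Here no tree is available, and we use a cancellation instead. Let $Y=\CP^4$. Take variables $y_1,y_2,y_3$ of weights $3,2,2$, and the equations
$$x_3-x_1^2=\tau^2y_2,\qquad x_2^2-x_4=\tau^2y_3,\qquad x_1y_2-y_3=\tau y_1,\qquad y_1^2+y_2^3+1=0.$$
For $\tau\neq0$ the first three equations express $y_1,y_2,y_3$ as polynomials in $x$ of degrees $3,2,2$. Put $A=x_3-x_1^2$ and $B=x_2^2-x_4$. Then
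$$\tau^6(y_1^2+y_2^3)=(x_1A-B)^2+A^3=x_3A^2-2x_1AB+B^2.$$
So the last equation has degree $5$, and we have a degeneration of the quintic. Its special fiber is
$$Z=C\times\C^2,\qquad C=\{y_1^2+y_2^3+1=0\}.$$
The coordinates on $\C^2$ are $x_1,x_2$, and on $Z$ we have $x_3=x_1^2$, $x_4=x_2^2$ and $y_3=x_1y_2$.

The curve $C$ has genus one. With $\rho=(1+|y_1|^2)^{1/3}+(1+|y_2|^2)^{1/2}$ it has mass $1$. Define
$$\Psi=\log(e^{f}+\rho\,e^{g}),\qquad f=2\log(1+|x_1|^2+|x_2|^2),\qquad g=\tfrac12\log(1+|x_1|^2).$$
This function is strictly plurisubharmonic on $Z$. The function $e^f$ is bounded by a multiple of $1+|x_3|^2+|x_4|^2$, and $\rho\,e^g$ by a multiple of $1+|x_1|+|y_2|+|y_3|$. Hence $\Psi-\Phi$ is bounded above.

We now put $dd^c\Psi$ into the form required by Proposition \ref{packing}. The function $\Psi$ is a convex function of
$$\xi_0=\log\rho,\qquad\xi_1=\log|x_1|^2,\qquad\xi_2=\log|x_2|^2.$$
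Over each point of $C$ it is a torus invariant K\"ahler potential on $\C^2$, which differs from $f$ by a bounded function. So its momentum map $p=(\partial\Psi/\partial\xi_1,\partial\Psi/\partial\xi_2)$ has the same image as that of $f$, namely $\{p\in\R^2_{\geq0}\,;\,|p|<2\}$. The coordinates
$$u_i=x_i\Big(\frac1\pi\,\frac{\partial\Psi}{\partial|x_i|^2}\Big)^{1/2}$$
identify this copy of $\C^2$ with $B^4_2$, and $\pi|u_i|^2=p_i$. Thus $(Z,dd^c\Psi)$ becomes $C\times B^4_2$ with the form $\std+d\Gamma$, where
$$\Gamma_p=W(\xi_0,p)\,d^c\log\rho,\qquad W=\partial\Psi/\partial\xi_0.$$
The forms $d\Gamma_p$ are positive, because $dd^c\Psi$ is a K\"ahler form. Put
$$H(p)=\min\Big\{1-\frac{p_2}{2},\ \frac23\,(2-p_1-p_2)\Big\}.$$
We claim that
\begin{equation}\label{weight}
W(\xi_0,p)\geq H(p)-3/\xi_0\qquad\text{for }\xi_0>0.
\end{equation}
By continuity we may assume that $p$ is in the open triangle. The function
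$$\psi(\xi_0)=\min_{\xi_1,\xi_2}\,(\Psi-p_1\xi_1-p_2\xi_2)$$
is convex, and its derivative is $W(\xi_0,p)$. Setting $\xi_1=\xi_2=0$ gives $\psi(0)\leq\log(9+\sqrt2)<3$.

Let $h=H(p)$. The definition of $H$ allows us to write
$$p=(1-h)\,p'+h\,(s,0),\qquad p'\in\R^2_{\geq0},\quad|p'|\leq2,\quad0\leq s\leq\tfrac12;$$
one can take $hs=\min\{p_1,h/2\}$. We have $f\geq p_1'\xi_1+p_2'\xi_2$ and $g\geq s\,\xi_1$. Therefore
$$\Psi\geq(1-h)f+h(\xi_0+g)\geq h\,\xi_0+p_1\xi_1+p_2\xi_2.$$
Thus $\psi(\xi_0)\geq h\,\xi_0$. By convexity $W\geq(\psi(\xi_0)-\psi(0))/\xi_0$, which proves (\ref{weight}).

Fix a small $\gamma>0$. Let $\Delta=\{p\in\R^2_{\geq0}\,;\,|p|\leq2-\gamma\}$ and $\Sigma=\{\rho\leq R\}$. For large $R$, Stokes' theorem and (\ref{weight}) give
$$\int_\Sigma d\Gamma_p=W(\log R,p)\int_\Sigma dd^c\log\rho>(1-\gamma)H(p)\qquad\text{on }\Delta.$$
The function $H$ is concave, and it is positive on $\Delta$. For $0\leq h\leq1$, the part of the triangle $|p|\leq2$ on which $H>h$ has area $2-3h+h^2$. Hence
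$$3!\int_{|p|\leq2}H=6\int_0^1(2-3h+h^2)\,dh=5.$$
Now let $\sum a_i^3<5$. Then each $a_i<5^{1/3}<2$. For small $\gamma$, Proposition \ref{packing} embeds the closed balls of capacities $a_i$ disjointly into $(Z,dd^c\Psi)$. Proposition \ref{transfer} completes the proof of Theorem \ref{threefolds}.\qed

\appendix

\section{Seshadri constants are not enough}\label{notenough}

Let $X\subset\CP^{n+1}$ be a smooth hypersurface of degree $d\geq2$, with hyperplane class $\mathcal H$. Let $\mathcal E$ be the exceptional divisor of the blowup at a point $x$. The \textbf{Seshadri constant} $\epsilon(x)$ is the largest $t$ for which $\mathcal H-t\mathcal E$ is nef. It is a lower bound for the Gromov width \cite{MP}, and it is the quantity estimated by toric degenerations in \cite{I}.

The tangent hyperplane at $x$ cuts out a divisor of some multiplicity $k\geq2$ at $x$. Its proper transform has class $\mathcal H-k\mathcal E$. Therefore
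$$0\leq(\mathcal H-\epsilon(x)\mathcal E)^{n-1}\cdot(\mathcal H-k\mathcal E)=d-k\,\epsilon(x)^{n-1},$$
and so $\epsilon(x)\leq(d/2)^{1/(n-1)}$. This number is smaller than $d^{1/n}$ exactly when $d<2^n$.

Thus in the range $d(n)\leq d<2^n$ the Gromov width is strictly larger than the Seshadri constant, for every smooth hypersurface and every point. For the quintic threefold,
$$\epsilon(x)\leq\sqrt{5/2}<1.59,\qquad\text{while the Gromov width is}\quad5^{1/3}>1.70.$$

On the other hand, if $2\leq d\leq n$, then the lines through a general point of $X$ give a nonzero Gromov--Witten invariant. The Gromov width is then at most $1$; see \cite{G,L}. So the conclusion of Theorem \ref{main} fails in these degrees.

\section{Proofs of Lemma \ref{charts} and Proposition \ref{packing}}\label{proofs}

\begin{proof}[Proof of Lemma \ref{charts}]
Let $U$ be a connected open surface with an area form. Let $N\subset U$ be the image of an area preserving embedding of a closed disc of area $p$, or of a cylinder $[0,p]\times\R/\Z$, such that $U\setminus N$ is connected. We first show that if $p<p'<\area U$, then the embedding extends to the disc of area $p'$, or to $[0,p']\times\R/\Z$.

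Extend it over a thin collar. The connected surface $U\setminus N$ contains a closed disc of area larger than $p'-p$. A diffeomorphism with compact support in $U\setminus N$ carries a small disc in the collar onto this one. The image of the collar then has area larger than $p'-p$. By Moser's theorem we can reparametrize it so as to preserve area, without changing it near $N$. Restricting gives the required extension, and its complement is again connected.

For (1) and (2), put $U_j=\{r<(j+1)\ep/2\}$ and $p_j=jm\ep/2$, for $0\leq j\leq\lceil2/\ep\rceil$. For small $\eta$ every $U_j$ is connected and has the genus of $C$, and $\area U_j>p_j$ by (\ref{area}). Start with a small disc in $U_0$, or with a thin cylinder along a nonseparating circle in $U_0$. Extend successively to area $p_j$ inside $U_j$. A point with area coordinate $y\in[p_{j-1},p_j]$ is sent into $U_j$, where $r<y/m+\ep$. For $\alpha$ take a Poincar\'e dual, with the appropriate sign, of a circle in $U_0$ that meets the first circle once.

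For (3), argue in the same way with $U_j=(0,(j+1)\delta/2)\times(0,1)$ and $p_j=j\delta/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{packing}]
Put $T(p)=\int_\Sigma d\Gamma_p$ and
$$P=H-\sum_j(a_j-|p|)_+.$$
This function is concave. Its integral is positive, since $\int_\Delta(a_j-|p|)_+=a_j^n/n!$. It equals $H$ outside $\tau\Delta$, where $\tau=\max a_j/\min b_i<1$. Take $K$ and $q_s$ from Lemma \ref{comparison}. Reparametrize $q_s$ to be constant near $s=0$ and $s=1$, and write $q=q_1$.

Since $T>H$, we can choose smooth functions $P'\geq P$ and $h_j>(a_j-|p|)_+$ on $\Delta$, and a number $\delta>0$, such that
$$P'+\sum h_j+2\delta<T\qquad\text{and}\qquad2\delta<T.$$
We still have $(K-P')\circ q<K$. Choose a nonseparating annulus $\mathcal A=[0,2]\times\R/\Z$ in the interior of $\Sigma$, with oriented coordinates $(s,\theta)$. There is a closed one-form $\alpha$ on $\Sigma$ that vanishes near $\partial\Sigma$ and equals $d\theta$ near $\mathcal A$.

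\emph{Step 1: prescribing the primitive on $\mathcal A$.} Let $f(s,p)$ be a smooth function with $\partial_sf>0$ at $s=0$ and $s=2$, and with $f(2,p)-f(0,p)<T(p)$. We claim that there is a family $\Gamma^f_p$ which equals $\Gamma_p$ near $\partial\Sigma$, equals $f\,d\theta$ on $\mathcal A$, and has $d\Gamma^f_p>0$ outside $\mathcal A$.

Choose a smooth family of two-forms of total integral $T(p)$ which equal $d\Gamma_p$ near $\partial\Sigma$, equal $\partial_sf\,ds\wedge d\theta$ on $\mathcal A$, and are positive outside $\mathcal A$. They have primitives, smooth in $p$, which equal $\Gamma_p$ near $\partial\Sigma$. On $\mathcal A$ such a primitive differs from $f\,d\theta$ by a closed form. We remove this difference by subtracting a multiple of $\alpha$ and the differential of a function supported near $\mathcal A$. This proves the claim.

Let $\beta\colon\R\to[0,1]$ be smooth and nondecreasing, equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$. Let $\Gamma^0$ and $\Gamma^1$ be the families given by the claim for
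$$f^0=\delta s,\qquad f^1=\delta s+K-(1-\beta(s))P'+\beta(s-1)\sum h_j.$$
Then $d\Gamma^0_p>0$ everywhere, and $d\Gamma_p^1>0$ outside the annulus $\mathcal A_1=[0,1]\times\R/\Z$.

\emph{Step 2: a path of symplectic forms.} First join $\Gamma$ to $\Gamma^0$ by a segment. All the corresponding forms are symplectic.

Next consider the diffeomorphism $D(s,\theta,u)=(s,\theta,q_s(u))$ of $\mathcal A_1\times F$. Since the isotopy is Hamiltonian, $D^*\std=\std+d(G\,ds)$ for a function $G(s,u)$ vanishing near $s=0$ and $s=1$. The forms
$$\std+d\Gamma^0+t\,d(G\,ds),\qquad0\leq t\leq1,$$
all have the same top power, so they are symplectic.

Finally, for $0\leq t\leq1$ define $\Omega_t=\std+d\big((1-t)\Gamma^0+t\,\Gamma^1\big)$ outside $\mathcal A_1\times F$. On $\mathcal A_1\times F$ define
$$\Omega_t=D^*\big(\std+d(f_t\,d\theta)\big),\qquad f_t=\delta s+t\Big((1-\beta)(K-P')+\beta\,K\circ q^{-1}\Big).$$
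The two formulas agree near $s=0$ and $s=1$, and $\Omega_0$ is the last form of the previous path. Since $K\circ q^{-1}>K-P'$, we have $\partial_sf_t>0$. So every $\Omega_t$ is symplectic.

\emph{Step 3: Moser's method.} Every form on this path is $\std+dA_t$, where $A_t$ vanishes on the fibers $F$, and $\dot A_t$ vanishes near $\partial\Sigma\times F$. Let $\zeta$ be the Hamiltonian vector field of $\ell=\sum p_i/b_i$ on $F$. Near $\Sigma\times\partial F$ the forms $A_t$ are invariant under $\zeta$, by the last assertion of Lemma \ref{comparison}. So $\zeta$ is the Hamiltonian vector field of $\ell$ there for all the forms on the path. Since $\dot A_t(\zeta)=0$, the Moser vector field preserves $\ell$ near $\Sigma\times\partial F$. It also vanishes near $\partial\Sigma\times F$. Its flow therefore exists on $\Sigma\times F$, and it identifies $\std+d\Gamma$ with $\Omega_1$.

\emph{Step 4: the balls.} Over $1\leq s\leq2$ we have $\Omega_1=\std+d(f^1d\theta)$, and $f^1$ increases strictly in $s$, by more than $\sum h_j$ in total. Use $f^1$ as a coordinate in place of $s$. We obtain disjoint regions $\{0<y<h_j(p)\}$ with the forms
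$$\std+d\big((y+S_j(p))\,d\theta\big),$$
where the $S_j$ are smooth functions on $\Delta$. Restrict to $0<\theta<1$. The Hamiltonian flow of $S_j$ for time $\theta$, taken with the appropriate sign, preserves $p$ and turns this form into $\std+dy\wedge d\theta$.

On the closed ball of capacity $a_j$ in $\C\times\C^{n-1}$ we have $\pi|w|^2\leq a_j-|p|<h_j(p)$. So Lemma \ref{charts}(3), applied to $w$ with a small enough error, embeds this ball into the $j$-th region.
\end{proof}

\end{document}
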